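\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Conf}{Conf}

\title{Fundamental groups of dual complexes of smoothable stable surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Dual complexes of degenerations are well understood for curves and for surfaces of Kodaira dimension zero. We show that for complex surfaces of general type their fundamental groups include Steinberg groups of all finitely presented algebras over finite fields with at least eight elements. As a consequence, there is a smoothable stable surface for which the fundamental group of the dual complex has property (T), has no nontrivial finite quotient, and contains every finitely presented group. Moreover, no algorithm decides whether the dual complex of a degeneration is simply connected.
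\end{abstract}
\maketitle

\section{Introduction}

Let $X \to S$ be a \emph{semistable degeneration} over $\mathbb{C}$. By this we mean a projective morphism with connected fibers from a smooth variety onto a smooth curve, which is smooth except over one point $0$, where the fiber $X_0$ is a reduced simple normal crossings (snc) divisor. The dual complex $\mathcal{D}(X_0)$ records how the components of $X_0$ meet. Its homotopy type is that of the Berkovich space of the generic fiber \cite{Berkovich}. We ask how complicated this homotopy type can be.

The answer is known in several cases. For curves, every connected graph occurs \cite[Appendix B]{Baker}. For K3 surfaces the complex is contractible or a homotopy $2$-sphere \cite{Kulikov}. De Fernex, Koll\'ar, and Xu \cite{dFKX} prove contractibility for rationally connected varieties, and Koll\'ar and Xu \cite{KollarXu} obtain strong restrictions for Calabi--Yau varieties. For surfaces of general type the natural limit is the stable surface of Koll\'ar, Shepherd-Barron, and Alexeev. Brown \cite{Brown} shows how to read the dual complex from such a limit when its normalization, with the conductor, is dlt. This leaves open which complexes actually arise.

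If one does not ask for a smoothing, there is no restriction. Kapovich and Koll\'ar \cite{KapovichKollar} realize every finitely presented group, and Koll\'ar \cite{Kollar} every finite complex, using projective snc varieties. Smoothability is a real constraint, however. Cartwright \cite{Cartwright} proves that the dual complex of a degeneration of surfaces is never homeomorphic to a closed surface of negative Euler characteristic. The standard constructions start from curves and abelian varieties and take products, finite quotients, and ample sections. They give fundamental groups assembled from finite, free, and free abelian groups. Over a local field one also obtains lattices of higher rank by uniformization \cite{Mustafin}, but this depends on the finiteness of the residue field. As far as we know, no example over $\mathbb{C}$ with an infinite Kazhdan fundamental group has appeared. Exotic fundamental groups of smooth projective surfaces themselves have been found by Toledo \cite{Toledo} and by Hu and Wu \cite{HuWu}, but such groups need not survive in any dual complex.

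Our main result attaches a degeneration of complex varieties to an arbitrary finitely presented algebra in positive characteristic. We write $\St_N(R)$ for the Steinberg group of a ring $R$.

\begin{theorem}\label{main}
Let $k$ be a finite field with at least $8$ elements, let $R$ be a finitely presented associative $k$-algebra, and let $d \geq 2$. For every sufficiently large $m$ there is a semistable degeneration $X \to S$ of complex varieties of dimension $d$, with $K_{X/S}$ relatively ample, such that
\[
\pi_1(\mathcal{D}(X_0)) \cong \St_{3m}(R).
\]
\end{theorem}

For $d=2$ the fiber $X_0$ is a smoothable stable surface, and $\mathcal{D}(X_0)$ is PL homeomorphic to the complex $\mathcal{C}(X_0)$ of \cite{Brown}. Suitable choices of $R$ show how far the general type case is from a classification like Kulikov's.

\begin{theorem}\label{universal}
Consider semistable degenerations $X \to S$ of complex surfaces with $K_{X/S}$ relatively ample.
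\begin{enumerate}
\item There is one for which $\pi_1(\mathcal{D}(X_0))$ contains every finitely presented group, has property (T), and has no nontrivial finite quotient.
\item There is no algorithm which decides, from equations over $\overline{\mathbb{Q}}$ for such a degeneration, whether $\mathcal{D}(X_0)$ is simply connected.
\end{enumerate}
\end{theorem}

In Section \ref{steinberg} we recall Steinberg groups and show how to assemble them from finite groups. Section \ref{dualcx} describes $\pi_1(\mathcal{D}(X_0))$ in terms of the generic fiber, and gives a way of modifying a family so as to control this group. In Section \ref{mainsection} we apply these results to a configuration space of points on a degenerating punctured line, and prove Theorem \ref{main}. Theorem \ref{universal} is deduced in Section \ref{application}.

\section{Steinberg Groups}\label{steinberg}

Rings are associative with unit, and $[x,y]=xyx^{-1}y^{-1}$.

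\begin{definition}\cite{Milnor}
Let $\Omega$ be a finite set with at least three elements. The group $\St_\Omega(R)$ has generators $x_{ij}(a)$, for $a \in R$ and $i\neq j$ in $\Omega$, and relations
\begin{itemize}
\item $x_{ij}(a)x_{ij}(b)=x_{ij}(a+b)$,
\item $[x_{ij}(a),x_{jl}(b)]=x_{il}(ab)$ if $i \neq l$,
\item $[x_{ij}(a),x_{hl}(b)]=1$ if $j \neq h$ and $i \neq l$.
\end{itemize}
It maps onto the group $\E_\Omega(R) \subset \GL_\Omega(R)$ generated by the elementary matrices $e_{ij}(a)$. For $\Omega=\{1,\ldots,N\}$ we write $\St_N(R)$ and $\E_N(R)$.
\end{definition}

From now on $k$ is a finite field with $q \geq 8$ elements. We use the following known results.

\begin{theorem}\label{known}
Let $N \geq 5$.
\begin{enumerate}
\item \cite{Silvester} If $\Lambda$ is a finitely generated free associative $k$-algebra, then $\St_N(\Lambda) \to \E_N(\Lambda)$ is an isomorphism.
\item \cite[Proposition 1]{Voronetsky} For any ring $R$, the natural map $\St_N(\Mat_3(R)) \to \St_{3N}(R)$ is an isomorphism.
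\item \textup{(Curtis--Tits, see \cite[Theorem 2.9.3]{GLS})} Let $G_i \subset \SL_N(k)$ be the copy of $\SL_2(k)$ on the indices $i,i+1$. Then $\SL_N(k)$ is the colimit of the groups $G_i$ and $\langle G_i,G_j\rangle$.
\item \cite{Bass} If $R$ is finite, then $\E_N(R)$ is normal in $\GL_N(R)$.
\end{enumerate}
\end{theorem}

In (1), Silvester shows that the kernel is the same for $\Lambda$ as for $k$, and for a finite field it is trivial \cite[\S 9]{Milnor}.

The next lemma is a form of the argument by which Krsti\'c and McCool \cite{KrsticMcCool} prove that Steinberg groups are finitely presented. Let $\Sigma$ be a group and let $|\Omega| \geq 6$. A \emph{family} is a collection $\xi=(\xi_{ij})_{i \neq j}$ of elements of $\Sigma$. Two families $\xi,\eta$ are \emph{compatible} if $[\xi_{ij},\eta_{hl}]=1$ whenever $j \neq h$ and $i \neq l$. Fix a family $\mathbf{1}$, and call $\xi$ \emph{balanced} if $[\xi_{ij},\mathbf{1}_{jl}]=\xi_{il}=[\mathbf{1}_{ij},\xi_{jl}]$ for distinct $i,j,l$.

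\begin{lemma}\label{families}
Suppose given a set of balanced families which contains $\mathbf{1}$, and in which any two members, equal or not, are compatible. Then it lies in a set $\mathcal{R}$ of families which is a ring with unit $\mathbf{1}$, in such a way that $x_{ij}(\xi) \mapsto \xi_{ij}$ defines a homomorphism $\St_\Omega(\mathcal{R}) \to \Sigma$.
\end{lemma}

\begin{proof}
Enlarge the given set to a maximal set $\mathcal{R}$ with the same properties. We use the following identity. If $x$ commutes with $z$, and $[y,z]$ commutes with $z$ and with $[x,y]$, then
\begin{equation}\label{hall}
[x,[y,z]]=[[x,y],z].
\end{equation}
Indeed, with $u=[x,y]$ we have $x[y,z]x^{-1}=[uy,z]=[y,z][u,z]$.

Let $\xi,\zeta \in \mathcal{R}$ and let $i,j,h,l$ be distinct. Applying \eqref{hall} to $\xi_{ij},\mathbf{1}_{jh},\zeta_{hl}$ gives $[\xi_{ij},\zeta_{jl}]=[\xi_{ih},\zeta_{hl}]$. So $(\xi\zeta)_{il}=[\xi_{ij},\zeta_{jl}]$ does not depend on $j$. By taking $j$ different from all other indices in sight, we see that $\xi\zeta$ is compatible with each family that is compatible with both $\xi$ and $\zeta$. Thus products are compatible with $\mathcal{R}$ and with one another. We may therefore apply \eqref{hall} to $\xi_{ij},\eta_{jh},\zeta_{hl}$ for any $\eta \in \mathcal{R}$, and get
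\[
[\xi_{ij},(\eta\zeta)_{jl}]=[(\xi\eta)_{ih},\zeta_{hl}].
\]
The cases $\xi=\mathbf{1}$ and $\zeta=\mathbf{1}$ show that products are balanced, so they lie in $\mathcal{R}$ by maximality. The general case is associativity.

Define $(\xi\pm\eta)_{ij}=\xi_{ij}\eta_{ij}^{\pm 1}$. By compatibility, addition is commutative, and the commutator $[\xi_{ij},\zeta_{jl}]$ commutes with all entries in positions $(i,j)$ and $(j,l)$. It is therefore additive in each variable. Hence sums and differences are balanced and lie in $\mathcal{R}$, and the distributive laws hold. The Steinberg relations hold by construction.
\end{proof}

\begin{proposition}\label{gluing}
Let $A_1,A_2$ be $k$-algebras with a common subalgebra $A_0$, and let $A=A_1 *_{A_0} A_2$ be the pushout of rings. Let $\Omega=I \cup J$, where $O=I \cap J$ has at least $6$ elements. Let $\alpha_1 \colon \E_I(A_1) \to \Sigma$ and $\alpha_2 \colon \E_J(A_2) \to \Sigma$ be homomorphisms such that
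\begin{enumerate}
\item $\alpha_1=\alpha_2$ on $\E_O(A_0)$,
\item $\alpha_1(e_{ij}(a))$ and $\alpha_2(e_{hl}(b))$ commute whenever $i,j,h,l$ are distinct.
\end{enumerate}
Then there is a homomorphism $\theta \colon \St_\Omega(A) \to \Sigma$ with $\theta(x_{ij}(a))=\alpha_\nu(e_{ij}(a))$ whenever the right side is defined. Its image is generated by the images of $\alpha_1$ and $\alpha_2$.
\end{proposition}

\begin{proof}
Order $\Omega$ so that $I$ is an initial segment and $J$ is a final segment. By Theorem \ref{known}(3) there is a homomorphism $\gamma \colon \SL_\Omega(k) \to \Sigma$ which agrees with $\alpha_1$ on $\SL_I(k)$ and with $\alpha_2$ on $\SL_J(k)$.

Name two elements of $O$ as $1$ and $2$. Let $Z \subset \SL_\Omega(k)$ be the stabilizer of the pair consisting of basis vector $1$ and dual basis vector $2$. It is generated by the $e_{ij}(\lambda)$ with $i \neq 2$ and $j \neq 1$, and it is enough to take those with $i,j \in I$ or $i,j \in J \setminus \{1,2\}$. Hence $\gamma(Z)$ commutes with $\alpha_1(e_{12}(a))$ for $a \in A_1$. So we may define
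\[
a_{ij}=\gamma(g)\,\alpha_1(e_{12}(a))\,\gamma(g)^{-1},
\]
where $g\in\SL_\Omega(k)$ is any element carrying our pair to basis vector $i$ and dual basis vector $j$. For $i,j \in I$ we have $a_{ij}=\alpha_1(e_{ij}(a))$. In the same way each element of $A_2$ defines a family, and the two definitions agree on $A_0$.

Even permutations of $\Omega$ act through $\gamma$ by permuting the indices of these families, and any four indices can be moved into $O$. It follows that the families coming from one algebra $A_\nu$ satisfy all Steinberg relations. It also follows that $[a_{ij},b_{hl}]=1$ for $a \in A_1$, $b \in A_2$ and distinct $i,j,h,l$. Let $\mathbf{1}$ be the family of $1\in k$. Writing
\[
b_{il}=[\mathbf{1}_{ih},b_{hl}], \qquad b_{hj}=[b_{hl},\mathbf{1}_{lj}], \qquad b_{ij}=[b_{il},\mathbf{1}_{lj}],
\]
we see in turn that $a_{ij}$ commutes with these three elements. Thus $a$ and $b$ are compatible, and Lemma \ref{families} applies. The maps $A_\nu \to \mathcal{R}$ are ring homomorphisms agreeing on $A_0$, so they induce $A \to \mathcal{R}$, and hence $\theta$. The last assertion holds because $A_1$ and $A_2$ generate $A$.
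\end{proof}

We will apply this to two finite rings. The use of triangular matrices here is modeled on Neeman, Ranicki, and Schofield \cite{NRS}.

\begin{example}\label{rings}
Let $\Lambda$ be a finitely generated free associative $k$-algebra and $A=\Mat_3(\Lambda)$, with matrix units $\varepsilon_{ij}$. Let $A_1$ consist of the upper triangular matrices whose $(i,j)$ entry has degree at most $j-i$. Let $A_2=\Mat_3(k)$ and $A_0=A_1 \cap A_2$. Then $A=A_1 *_{A_0} A_2$.

To see this, note that the pushout contains the matrix units of $A_2$, so it has the form $\Mat_3(\Lambda')$ for a $k$-algebra $\Lambda'$. For each variable $z$ of $\Lambda$, the elements $z\varepsilon_{12}$ and $z\varepsilon_{23}$ of $A_1$ map to matrices $z'\varepsilon_{12}$ and $z''\varepsilon_{23}$, because the $\varepsilon_{ii}$ lie in $A_0$. The equation $(z\varepsilon_{12})\varepsilon_{23}=\varepsilon_{12}(z\varepsilon_{23})$ gives $z'=z''$. These elements generate $A_1$ together with $A_0$, so $z \mapsto z'$ defines an inverse to $\Mat_3(\Lambda') \to A$.
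\end{example}

\section{Dual Complexes}\label{dualcx}

Let $K$ be the algebraic closure of $\mathbb{C}(t)$ in the field of Puiseux series, and let $\mathcal{O}$ be its valuation ring. A \emph{$K$-variety} will be smooth, connected, and quasi-projective. Any finite diagram of schemes of finite presentation over $K$ or $\mathcal{O}$ is defined over a smooth curve $S$ with $\mathbb{C}(S) \subset K$, on which the valuation has a center $0$. Letting the roots of $t$ take small positive values traces out an arc in $S$ ending at $0$.

Along this arc a $K$-variety $W$ gives a topologically trivial family of complex manifolds $W_t$ \cite{Verdier}. We set $\pi(W)=\pi_1(W_t)$. This group is functorial up to conjugation. By the Riemann existence theorem, its subgroups of finite index correspond to connected finite \'etale covers of $W$.

\begin{definition}
A \emph{tube} in $W$ is a smooth irreducible quasi-projective $\mathcal{O}$-scheme $\mathcal{T}$ with nonempty connected special fiber $T$, together with a $K$-morphism $\mathcal{T}_K \to W$. Pushing loops from $T$ into the nearby fibers of the submersion $\mathcal{T} \to S$ gives a homomorphism $\pi_1(T) \to \pi(W)$, defined up to conjugation. An element of $\pi(W)$ is \emph{elliptic} if it is conjugate into the image for some tube. We write $\bar\pi(W)$ for the quotient of $\pi(W)$ by the subgroup generated by the elliptic elements.
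\end{definition}

We may \emph{shrink} a tube by removing a closed subset which does not contain $T$. This does not change the image of $\pi_1(T)$. If $W$ lies in the generic fiber of a projective family over $S$, then after shrinking, the map $\mathcal{T}_K \to W$ extends to a map from $\mathcal{T}$ to that family. This is the valuative criterion at the generic point of $T$.

The definition is a complex analytic version of the description of tempered fundamental groups by strata, for which see Lepage \cite{Lepage}. Its advantage for us is that it does not refer to a model.

\begin{lemma}\label{functorial}
\leavevmode
\begin{enumerate}
\item Morphisms send elliptic elements to elliptic elements.
\item An element of $\pi(W \times W')$ is elliptic if and only if both of its components are.
\item If $W' \to W$ is a connected finite \'etale cover, then an element of $\pi(W')$ is elliptic if and only if it is elliptic in $\pi(W)$.
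\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion is immediate, and the second follows by taking products of tubes. For the third, pull the cover back to a tube $\mathcal{T}$ in $W$. By Abhyankar's lemma and purity of the branch locus \cite[X.3]{SGA1}, after a ramified base change of $S$ it extends to a finite \'etale cover $\mathcal{T}' \to \mathcal{T}$. Suppose that a loop in $W'_t$ projects to a loop freely homotopic to one pushed off from $T$. Lifting the homotopy shows that the loop is freely homotopic to one pushed off from a connected component of the special fiber of $\mathcal{T}'$. A neighborhood of this component is a tube in $W'$.
\end{proof}

\begin{proposition}\label{realize}
Let $W$ be a $K$-variety and $d \geq 2$. There is a semistable degeneration $X \to S$ of relative dimension $d$, with $K_{X/S}$ relatively ample, such that $\pi_1(\mathcal{D}(X_0)) \cong \bar\pi(W)$.
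\end{proposition}

\begin{proof}
We first ignore the dimension and the canonical class. Compactify $W$ by an snc divisor and apply semistable reduction \cite{KKMS}. After a base change we get a semistable degeneration $X \to S$ and a horizontal divisor $\Delta$ such that $X_0+\Delta$ is snc, $W=(X \setminus \Delta)_K$, and each component of $\Delta$ has irreducible general fiber. Let $D_i$ be the components of $X_0$, and let $D_i^\circ \subset D_i$ be the complement of the other components.

Over a small disk, $X$ deformation retracts onto $X_0$. The resulting map $X_t \to X_0$ may be chosen to have compact tori as fibers, and so that the preimage of $D_i$ is a manifold with corners with interior $D_i^\circ$ \cite{Clemens,NakayamaOgus}. These preimages cover $X_t$. The nerve of the cover, with one simplex for each connected component of an intersection, is $\mathcal{D}(X_0)$. Covering spaces of the nerve are the same as covering spaces of $X_t$ which are trivial on each piece. The same applies to the cover of $X_0$ by the $D_i$. Hence
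\[
\pi_1(\mathcal{D}(X_0))=\pi_1(X_t)/\langle\!\langle \pi_1(D_i^\circ)\rangle\!\rangle=\pi_1(X_0)/\langle\!\langle \pi_1(D_i)\rangle\!\rangle .
\]

Consider the surjection $\pi(W) \to \pi_1(X_t) \to \pi_1(\mathcal{D}(X_0))$. After shrinking, any tube maps to $X$, with $T$ mapping into some $D_i$. So elliptic elements lie in the kernel. Conversely, $D_i^\circ \setminus \Delta$ is the special fiber of a tube, and its fundamental group surjects onto $\pi_1(D_i^\circ)$. The kernel of $\pi(W) \to \pi_1(X_t)$ is generated by the meridians of the components of $\Delta_t$. These are elliptic, since each component of $\Delta$ meets some $D_i^\circ$ transversally. Therefore $\pi_1(\mathcal{D}(X_0))=\bar\pi(W)$.

Now multiply $X$ by a projective space so that the relative dimension exceeds $d$, and cut it down to relative dimension $d$ by general very ample divisors, shrinking $S$ as needed. By Bertini's theorem each cut is semistable, the strata of dimension at least $2$ remain irreducible, and each stratum of dimension $1$ becomes a nonempty finite set. The relative dimension before each cut is at least $3$. So the $1$-skeleton of the dual complex is unchanged, and each $2$-cell is replaced by one or more copies of itself. This preserves the fundamental group. If the last divisor is sufficiently ample, then $K_{X/S}$ is relatively ample by adjunction.
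\end{proof}

The group $\bar\pi(W)$ is obtained by killing all elliptic elements, and we want to kill only some of them. For this we use a degenerating version of the Godeaux--Serre construction \cite{Serre}.

\begin{lemma}\label{godeaux}
Let $G$ be a finite group with normal subgroups $N_1,\ldots,N_c$, where $c \geq 1$. There is a $K$-variety $Y$ with $\pi(Y)=G$ whose set of elliptic elements is $N_1 \cup \cdots \cup N_c$.
\end{lemma}

\begin{proof}
Let $\mathbb{P}$ be the projectivization of the sum of six copies of the regular representation. Then $\dim \mathbb{P}=b+2$ with $b \geq 3$, and the locus $\Phi$ where the action is not free has codimension at least $3$. Fix a sufficiently large and divisible degree. The $N_i$-invariant forms of this degree are the sections of a high power of an ample line bundle on $\mathbb{P}/N_i$. So they have no base points, and their $1$-jets can be prescribed at any set of at most $|G|$ points of $\mathbb{P} \setminus \Phi$ lying in distinct $N_i$-orbits.

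Choose general $N_i$-invariant forms $f_{ij}$ for $1 \leq j \leq b$, and consider the hypersurfaces $gf_{ij}=0$, indexed by the triples $(i,j,gN_i)$. At any point outside $\Phi$ the $1$-jets of their equations vary independently. By the usual dimension count, they are smooth and meet transversally outside $\Phi$. In particular no point outside $\Phi$ lies on more than $b+2$ of them. Set
\[
F_j=\prod_{i=1}^c\ \prod_{g \in G/N_i} gf_{ij}.
\]
These forms are $G$-invariant. Their common zero locus $Z_0$ is a surface disjoint from $\Phi$, since it is a finite union of intersections of $b$ general members of base point free linear systems.

Let $F'_j$ be general $G$-invariant forms with $\deg F'_j=\deg F_j$, and define $\mathcal{Z} \subset \mathbb{P}_{\mathcal{O}}$ by the equations $F_j+tF'_j=0$. The $F'_j$ alone cut out a smooth surface, so the general fiber of $\mathcal{Z}$ is a smooth complete intersection surface, and is simply connected. The group $G$ acts freely on $\mathcal{Z}$. Thus $Y=\mathcal{Z}_K/G$ has $\pi(Y)=G$.

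The surface $f_{i1}=\cdots=f_{ib}=0$ is connected and is preserved by $N_i$. Removing the other hypersurfaces from it leaves a connected open subset of $Z_0$ along which $\mathcal{Z}$ is smooth over $\mathcal{O}$. Its quotient by $N_i$ is the special fiber of a tube in $Y$, and the image of its fundamental group is $N_i$. So the elements of $N_i$ are elliptic.

Conversely, take any tube and shrink it so that it maps to $\mathcal{Z}/G$. The image $G'$ of $\pi_1(T)$ in $G$ is the stabilizer of a connected component $\widetilde{T}$ of the induced $G$-torsor over $T$. This component is irreducible and maps $G'$-equivariantly to $Z_0$. The triples $(i,j,gN_i)$ whose hypersurface contains its image form a $G'$-stable set of at most $b+2$ elements, in which every $j$ occurs. Since $b+2<2b$, some $j$ occurs exactly once. Then $G'$ fixes the corresponding coset $gN_i$, so $G' \subset N_i$.
\end{proof}

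\begin{proposition}\label{select}
Let $U$ be a $K$-variety, and let $\psi_1,\ldots,\psi_c$ be homomorphisms from $\pi(U)$ to finite groups, where $c \geq 1$. Let $\mathcal{N}$ be the subgroup generated by the elliptic elements which are killed by at least one $\psi_i$. Then $\pi(U)/\mathcal{N} \cong \bar\pi(W)$ for some $K$-variety $W$.
\end{proposition}

\begin{proof}
Let $G$ be the product of the finite groups, let $N_i$ be the kernel of the $i$th projection, and take $Y$ from Lemma \ref{godeaux}. Let $W \to U \times Y$ be the cover corresponding to the graph of $(\psi_1,\ldots,\psi_c)$. Then $\pi(W) \cong \pi(U)$, and by Lemma \ref{functorial} its elliptic elements are exactly the given generators of $\mathcal{N}$.
\end{proof}

\section{Main Result}\label{mainsection}

Let $R$ be a finitely presented $k$-algebra. Write $R=\Lambda/(\omega_1,\ldots,\omega_c)$, where $\Lambda$ is a finitely generated free algebra and $c \geq 1$. We may assume that each $\omega_i$ is the difference of a variable and a polynomial of degree at most $2$ in the other variables. To arrange this, introduce new variables for products, two factors at a time, until the original relations have degree at most $1$. Then replace each such relation $\omega$ by the two relations $z-\omega$ and $z$, where $z$ is a new variable. In particular each $\Lambda/(\omega_i)$ is again a free algebra. Let $A,A_0,A_1,A_2$ be as in Example \ref{rings}.

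Choose $\chi \in k$ such that $-\chi$ generates $k^\times$. As $q-1 \geq 7$, we have $\chi \neq 0,\pm 1$ and $1+\chi+\chi^2 \neq 0$. Choose generators $g_1,\ldots,g_r$ of the $k$-algebra $A_1$ such that
\[
g_i \text{ and } g_i-1 \text{ are invertible}, \qquad g_1\cdots g_r=\chi .
\]
This is possible for every large $r$. Indeed, $A_1$ is spanned by elements $a$ with $a^2=a$ or $a^2=0$. We take the pairs $\chi+a,(\chi+a)^{-1}$, then any number of pairs $\chi,\chi^{-1}$, and finally either $\chi$ or $\chi^2,\chi^{-1}$. Choose generators $h_1,\ldots,h_s$ of $A_2$ with the same properties. Put
\[
l=2q-3, \qquad n=2l, \qquad N=r+n+s, \qquad m=N-2 .
\]
Then $\chi^{l+1}=\chi^{n+2}=1$, and $m$ can be any sufficiently large integer.

\begin{definition}
$U$ is the $K$-variety of unordered configurations of $n$ distinct points in $\mathbb{A}^1 \setminus \{t,2t,\ldots,rt,1,2,\ldots,s\}$, and $B=\pi(U)$.
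\end{definition}

Our strategy is to construct a representation $B \to \GL_m(A)$ which has finite image on every tube. We then show that, up to finite index, the relations visible inside tubes already define $\St_m(A)$. Passing to finite quotients of local fundamental groups in order to produce projective varieties is an idea we take from Bogomolov and Katzarkov \cite{BogomolovKatzarkov}.

We call $t,\ldots,rt$ the left punctures and $1,\ldots,s$ the right punctures. Take as base point a configuration of $n$ real points between $rt$ and $1$. An element of $B$ gives a braid on $N$ strands in which only the middle $n$ strands move. For $0 \leq j \leq n$, let $C_j$ be a circle about the origin enclosing just the left punctures and the first $j$ moving points. Let $V_j \subset B$ be the subgroup of braids which do not cross $C_j$.

\begin{lemma}\label{ellipticbraids}
An element of $B$ is elliptic if and only if it is conjugate into some $V_j$.
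\end{lemma}

\begin{proof}
Let $T=\Conf_j(\mathbb{C} \setminus \{1,\ldots,r\}) \times \Conf_{n-j}(\mathbb{C} \setminus \{0,\ldots,s\})$. The map $(x,x') \mapsto tx \cup x'$ makes a neighborhood of the special fiber of $T \times \Spec \mathcal{O}$ into a tube, and the image of $\pi_1(T)$ is conjugate to $V_j$.

Conversely, a tube in $U$ is given by a monic polynomial $\sum c_iz^i$ of degree $n$ with coefficients regular on $\mathcal{T}_K$. After shrinking, each nonzero $c_i$ is $t^{\mu_i}$ times a unit on $\mathcal{T}$, with $\mu_i \in \mathbb{Q}$. Fix an irrational $\lambda \in (0,1)$, and let $j$ be the unique index minimizing $\mu_j+j\lambda$. Along a given loop pushed off from $T$, the term $c_jz^j$ dominates the sum of the others on the circle $|z|=t^\lambda$ once $t$ is small. So the braid does not cross this circle. The circle separates the left punctures from the right ones and encloses $j$ roots, so the braid is conjugate into $V_j$.
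\end{proof}

Let $\sigma_1,\ldots,\sigma_{n-1}$ be the half twists of adjacent moving points. Let $\tau_i$ be the standard pure braid in which the first moving point encircles the $i$th left puncture. Its mirror image $\tau'_i$ has the last moving point encircle a right puncture. These braids generate $B$. For $0<j<n$ set
\[
L_j=\langle \tau_1,\ldots,\tau_r,\sigma_1,\ldots,\sigma_{j-1}\rangle, \qquad
L'_j=\langle \sigma_{j+1},\ldots,\sigma_{n-1},\tau'_1,\ldots,\tau'_s\rangle,
\]
and define $L_n$ and $L'_0$ by the same formulas. The groups $L_j$ and $L'_j$ commute, and we have $L_j \subset V_j \cap V_n$ and $L'_j \subset V_j \cap V_0$.

The representation we use is an instance of the Long--Moody construction \cite{Long}, and is closely related to middle convolution \cite{Katz}. Let
\[
(\kappa_1,\ldots,\kappa_N)=(g_1,\ldots,g_r,\chi,\ldots,\chi,h_1,\ldots,h_s).
\]
A vector $p \in A^N$ determines affine maps $F_i(z)=p_i+\kappa_i(z-p_i)$ of $A$, where $F_i$ has linear part $\kappa_i$ and unique fixed point $p_i$. Braids on $N$ strands act on $N$-tuples of invertible affine maps by the moves
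\[
(F_i,F_{i+1}) \mapsto (F_iF_{i+1}F_i^{-1},F_i).
\]
We compose braids so that this is a left action. Elements of $B$ preserve the linear parts, because $\chi$ is central and erasing the moving strands leaves the trivial braid. Hence $B$ acts linearly on the right $A$-module $A^N$. The product $F_1\cdots F_N$ is the translation by
\[
\ell(p)=\sum_i \kappa_1\cdots\kappa_{i-1}(1-\kappa_i)p_i ,
\]
so $B$ preserves $\ell$. It also fixes the constant vectors, on which $\ell$ vanishes.

\begin{definition}
$\rho$ is the representation of $B$ on $H=\ker \ell/(1,\ldots,1)A$.
\end{definition}

We introduce coordinates adapted to the two groups of punctures. Let $y_0$ be the fixed point of $F_1\cdots F_r$, let $y_j=p_{r+j}$ for $1 \leq j \leq n$, and let $y_{n+1}$ be the fixed point of $F_{r+n+1}\cdots F_N$. Put $\xi_i=p_i-y_0$ for $1\leq i<r$. The coefficients of $\ell$ are units, so $(p_1,\ldots,p_r) \mapsto (\xi_1,\ldots,\xi_{r-1},y_0)$ is an invertible change of coordinates over $A_1$. We make the analogous change over $A_2$ on the right. Then $\ell=(1-\chi)\sum \chi^jy_j$, and so
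\begin{equation}\label{decomposition}
H=A^{r-1} \oplus (M \otimes_k A) \oplus A^{s-1} \cong A^m,
\end{equation}
where $M=\{y \in k^{n+2} : \sum \chi^jy_j=0\}/k(1,\ldots,1)$ has dimension $n$.

\begin{lemma}\label{finite}
Each $\rho(V_j)$ is finite.
\end{lemma}

\begin{proof}
The group $V_j$ is the product of two commuting subgroups, supported inside and outside $C_j$. They lie in $V_n$ and $V_0$ respectively, so it is enough to treat these two groups. In the coordinates $p_i$, the group $V_n$ acts by matrices over the finite ring $A_1$.

A braid in $V_0$ treats the left punctures as a single strand. It acts on the shorter tuple $(F_1\cdots F_r,F_{r+1},\ldots,F_N)$, whose linear parts lie in $A_2$, and it conjugates $F_1,\ldots,F_r$ simultaneously by a word in that tuple. Each $\xi_i$ is multiplied on the left by the linear part of this word. So in the coordinates $\xi_i,y_0,p_{r+1},\ldots,p_N$, the group $V_0$ acts by matrices over the finite ring $A_2$.
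\end{proof}

We next show that these finite groups are large. For a vector $w\in H$ and a linear form $\psi$ on $H$, we write $w\psi$ for the endomorphism $x \mapsto w\psi(x)$. Let $\epsilon_0,\ldots,\epsilon_{n+1}$ be the basis of $k^{n+2}$, and for $0 \leq i \leq n$ put
\[
v_i=\chi\epsilon_i-\epsilon_{i+1} \in M, \qquad f_i=y_{i+1}-y_i \in M^* .
\]
Then $\rho(\sigma_i)=1+v_if_i$, and the only nonzero pairings among these vectors and forms are
\[
f_{i-1}(v_i)=\chi, \qquad f_i(v_i)=-1-\chi, \qquad f_{i+1}(v_i)=1 .
\]
To compute $\tau_i$, carry $F_{r+1}$ to position $i+1$ by inverse moves, conjugate $F_i$ and $F_{r+1}$ by $F_iF_{r+1}$, and carry the latter back. This gives $\rho(\tau_i)=1+u_i\phi_i$, where $\phi_i=y_1-p_i$ and, in the coordinates $p$, the nonzero entries of $u_i$ are
\[
(u_i)_i=(1-\chi)g_i, \quad (u_i)_a=(1-\chi)(g_i-1) \ \ (i<a \leq r), \quad (u_i)_{r+1}=g_i-1 .
\]
In particular $\phi_i(v_1)=\chi$ and $f_1(u_i)=1-g_i$.

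Let $M_j$ be the span of $v_0,\ldots,v_{j-1}$, and let $M_j^*$ be the span of $f_0,\ldots,f_{j-1}$. The annihilator of $M_j^*$ is the span $M'_j$ of $v_{j+1},\ldots,v_n$. If $\chi^{j+1} \neq 1$ then $M=M_j \oplus M'_j$, since in that case $\epsilon_0+\cdots+\epsilon_j$ does not satisfy $\sum\chi^iy_i=0$. On the other hand $\chi^{l+1}=1$, so we have nonzero elements
\[
v=\epsilon_0+\cdots+\epsilon_l \in M_l, \qquad f=y_0+\chi y_1+\cdots+\chi^ly_l \in M_l^*,
\]
and $f(v)=0$. When $A_1=k$, results like part (1) of the next proposition are well known; see V\"olklein \cite{Volklein}.

\begin{proposition}\label{large}
Let $5 \leq j \leq n$.
\begin{enumerate}
\item If $\chi^{j+1} \neq 1$, then $\rho(L_j)$ contains all elementary matrices over $A_1$ on $A^{r-1} \oplus (M_j \otimes A)$, extended by the identity on $(M'_j \otimes A) \oplus A^{s-1}$. Here we use the standard basis of $A^{r-1}$ and any basis of $M_j$.
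\item The group $\rho(L_l)$ contains $1+vaf$ for every $a \in A_1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $G=\rho(L_j)$. Let $P=A_1^{r-1} \oplus (M_j \otimes A_1)$, and let $P^*$ be the left $A_1$-module generated by the $\xi_i$ and $M_j^*$. In the coordinates $p$, the module $P$ consists of the vectors in $A_1^{r+j} \cap \ker \ell$. It is generated by $u_1,\ldots,u_r,v_1,\ldots,v_{j-1}$, as these are in echelon form with invertible leading entries. Likewise $P^*$ is generated by $\phi_1,\ldots,\phi_r,f_1,\ldots,f_{j-1}$.

We first find a copy of $\SL_2(k)$. Let $\Pi$ be the $k$-span of $v_{j-2},v_{j-1}$, and let $\Pi^*$ be that of $f_{j-2},f_{j-1}$. Their pairing has determinant $1+\chi+\chi^2 \neq 0$. The braids $\sigma_{j-2},\sigma_{j-1}$ act trivially on the annihilator of $\Pi^*$. They give two elements of order $q-1 \geq 7$ in $\PGL(\Pi)$, whose four fixed points are distinct. By Dickson's theorem \cite[II.8]{Huppert}, a subgroup of $\PGL_2(k)$ with no fixed point over $\bar{k}$ is dihedral, tetrahedral, octahedral, icosahedral, or isomorphic to $\PSL_2(k')$ or $\PGL_2(k')$ for a subfield $k'$. Our two elements rule out the first four cases. They also force $k'=k$, since elements of $\PGL_2(k')$ have order at most $|k'|+1$. Passing to the commutator subgroup gives $\SL(\Pi) \subset G$.

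Now consider
\[
Z=\{w \in \ker f_{j-1} : 1+\lambda wf_{j-1} \in G \text{ for all } \lambda \in k\}.
\]
This is a $k$-subspace. It is stable under the $\tau_i$ and under $\sigma_1,\ldots,\sigma_{j-3}$, because these fix $f_{j-1}$. So if $w \in Z$, then $u_i\phi_i(w) \in Z$, and $v_if_i(w) \in Z$ for $1\leq i \leq j-3$. Since $\SL(\Pi)\subset G$, the space $Z$ contains $w_0=(1+\chi)v_{j-2}+v_{j-1}$. We have $f_{j-3}(w_0) \neq 0$, so $Z$ contains successively $v_{j-3},\ldots,v_1$. If $v_1a \in Z$, then $u_ia \in Z$, and hence $v_1(1-g_i)a \in Z$. The $g_i$ generate $A_1$, so $Z$ contains $v_1A_1$ and all $u_iA_1$.

Let $Q \subset P$ be the annihilator of $\Pi^*$, and let $Q^* \subset P^*$ be the annihilator of $\Pi$. The module $Q$ is generated by the $u_i$, by $v_1,\ldots,v_{j-4}$, and by one vector in $v_{j-3}+kw_0$. All of these lie in $Z$. Let $e_1,e_2$ and $e_1^*,e_2^*$ be dual bases of $\Pi$ and $\Pi^*$. Conjugating by $\SL(\Pi)$, we find that $1+we_\nu^* \in G$ for $\nu=1,2$ and for $w$ in a generating set of $Q$ which contains $v_1A_1$.

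The dual argument applies to the transvections $1+v_{j-1}\psi$, starting from $\psi=(1+\chi)f_{j-2}+\chi f_{j-1}$. It produces $f_{j-3},\ldots,f_1$, then $A_1f_1$, and then $A_1(1-g_i)\phi_i=A_1\phi_i$. So $1+e_\nu\psi \in G$ for $\psi$ in a generating set of $Q^*$ which contains $f_1$.

Finally we use the identity
\[
[1+w\psi,1+w'\psi']=1+w\psi(w')\psi' \qquad \text{if } \psi(w)=\psi'(w')=\psi'(w)=0 .
\]
Applied to $1+e_1f_1$ and $1+v_1ae_2^*$, it shows that $1+e_1ae_2^* \in G$ for all $a \in A_1$. Similarly $1+e_2ae_1^* \in G$. Taking commutators with these, and then products, gives $1+we_\nu^* \in G$ and $1+e_\nu\psi \in G$ for all $w \in Q$ and $\psi \in Q^*$. One more commutator gives $1+w\psi \in G$ whenever $w\in Q$, $\psi\in Q^*$ and $\psi(w)=0$.

For $j=l$ we have $v \in Q$ and $f \in Q^*$, which proves (2). If $\chi^{j+1} \neq 1$, we have proved (1) for a basis of $M_j$ consisting of $e_1,e_2$ and a basis of $M_j \cap Q$. It follows for any basis, since constant invertible matrices normalize the elementary group.
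\end{proof}

Reversing the order of the $F_i$ and inverting them reflects braids, exchanges left and right, and replaces $\chi$ by $\chi^{-1}$. This preserves our hypotheses, and changes $v$ and $f$ only by nonzero scalars. So the mirror image of Proposition \ref{large} holds for the groups $L'_j$, the spaces $M'_j$, and the ring $A_2$. In particular $1+vaf \in \rho(L'_l)$ for $a \in A_2$. For $a\in A_0$ the same transvection thus comes from both sides of $C_l$. This is what amalgamates the two finite rings.

Choose a basis of $M$, indexed by $O=O_1 \sqcup O_2$, which consists of bases of $M_{l-1}$ and $M'_{l-1}$. Let $I$ index the resulting basis of the first two summands of \eqref{decomposition}, and let $J$ index that of the last two.

\begin{proposition}\label{colimit}
There is a subgroup $B' \subset B$ of finite index such that
\begin{enumerate}
\item $\rho(B')=\E_m(A)=\E_{3m}(\Lambda)$,
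\item the kernel of $\rho|_{B'}$ is generated by elliptic elements,
\item every element of $\E_I(A_1)$ is the image of an elliptic element of $B'$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\widehat{B}$ be the quotient of $B$ by the normal closure of the groups $V_j \cap \ker\rho$. Then $\rho$ factors through $\widehat{B}$, and the inclusions of the $V_j$ induce homomorphisms $\iota_j \colon \rho(V_j) \to \widehat{B}$ with $\rho\iota_j=\mathrm{id}$. By Proposition \ref{large} and its mirror image, $\iota_n$ and $\iota_0$ restrict to
\[
\alpha_1 \colon \E_I(A_1) \to \widehat{B}, \qquad \alpha_2 \colon \E_J(A_2) \to \widehat{B}.
\]
We check the two hypotheses of Proposition \ref{gluing}.

Let $\tau$ be the braid in which the first moving point encircles all of the left punctures. The group $\langle \tau,\sigma_1,\ldots,\sigma_{n-1}\rangle$ lies in $V_0 \cap V_n$, so $\iota_0=\iota_n$ on its image. It preserves \eqref{decomposition} and acts on the outer summands by powers of $\chi$. On $M$ it acts as $L_n$ does for the data $r=s=1$, $g_1=h_1=\chi$, $A=A_1=A_2=k$, to which the proof of Proposition \ref{large} also applies. Hence the commutator subgroup of its image contains $\SL(M)$, and $\alpha_1=\alpha_2$ on $\SL(M)$.

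For $a \in A_0$, choose $\beta \in L_l$ and $\beta' \in L'_l$ which both map to $1+vaf$. Then $\beta^{-1}\beta' \in V_l \cap \ker\rho$, so $\beta=\beta'$ in $\widehat{B}$. As $\beta \in V_n$ and $\beta' \in V_0$, the maps $\iota_n$ and $\iota_0$ agree on $1+vaf$. The conjugates of this element under $\SL(M)$ include every $e_{ij}(a)$ with $i,j \in O$. This proves the first hypothesis.

For the second, take disjoint pairs of indices in $I$ and in $J$. After conjugating by an even permutation of $O$, the first pair avoids $O_2$ and the second avoids $O_1$. By Proposition \ref{large}, the two elements in question then come from $L_{l-1}$ and $L'_{l-1}$, so they commute.

Let $\Sigma \subset \widehat{B}$ be generated by the images of $\alpha_1$ and $\alpha_2$. Proposition \ref{gluing} and Example \ref{rings} give a surjection $\theta \colon \St_m(A) \to \Sigma$ such that $\rho\theta$ is the natural map to $\E_m(A)$. By parts (1) and (2) of Theorem \ref{known}, this map is an isomorphism onto $\E_{3m}(\Lambda)$. So $\rho$ maps $\Sigma$ isomorphically onto $\E_{3m}(\Lambda)$.

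We show that $\Sigma$ has finite index. It is generated by the image of $\alpha_1$ and by $\alpha_2(\E_{J \setminus O_1}(A_2))$. We have $L_{l-1} \subset V_n$ and $\rho(L_{l-1}) \subset \GL_I(A_1)$, so $L_{l-1}$ normalizes the first group by Theorem \ref{known}(4). It commutes with the second, which comes from $L'_{l-1}$. Thus $L_{l-1}$ normalizes $\Sigma$, and by symmetry so does $L'_{l-1}$. The group $B$ is generated by $L_{l-1}$, $L'_{l-1}$, and $\sigma_1^{-1}\sigma_{l-1}$. The last element lies in $V_n$ and maps to $\SL(M)$, so its class lies in $\Sigma$. Hence $\Sigma$ is normal, and $\widehat{B}/\Sigma$ is a quotient of $\rho(V_{l-1})$, which is finite.

Let $B'$ be the preimage of $\Sigma$ in $B$. The kernel of $\rho|_{B'}$ is the kernel of $B \to \widehat{B}$, so (2) follows from Lemma \ref{ellipticbraids}. Any element of $V_n$ which maps into $\E_I(A_1)$ lies in $B'$, and this gives (3).
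\end{proof}

It remains to impose the relations of $R$.

\begin{proof}[Proof of Theorem \ref{main}]
Let $U' \to U$ be the finite \'etale cover with $\pi(U')=B'$. By Lemma \ref{functorial}, its elliptic elements are the elliptic elements of $B$ which lie in $B'$. By Lemmas \ref{ellipticbraids} and \ref{finite}, and since $B'$ has finite index, their images form finitely many conjugacy classes in $\E_{3m}(\Lambda)$.

Let $\Lambda_i=\Lambda/(\omega_i)$, and let $\rho_i \colon B' \to \E_{3m}(\Lambda_i)$ be the reduction of $\rho$. The algebra $\Lambda_i$ is free, and setting all of its monomials of some large degree equal to zero gives a finite ring. Let $\psi_i$ be the reduction of $\rho_i$ to this ring. Only finitely many conjugacy classes are involved, so we can choose the degree such that an elliptic element is killed by $\psi_i$ if and only if it is killed by $\rho_i$. Let $\mathcal{N} \subset B'$ be generated by the elliptic elements killed by at least one $\psi_i$.

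We claim that $\mathcal{N}$ is the kernel of the surjection
\[
B' \longrightarrow \E_{3m}(\Lambda)=\St_{3m}(\Lambda) \longrightarrow \St_{3m}(R).
\]
By Theorem \ref{known}(1) we have $\E_{3m}(\Lambda_i)=\St_{3m}(\Lambda_i)$. So the surjection factors through each $\rho_i$, and it kills $\mathcal{N}$. Conversely, $\mathcal{N}$ contains the kernel of $\rho|_{B'}$ by Proposition \ref{colimit}(2). Since $\omega_i$ has degree at most $2$, we have $\omega_i\varepsilon_{13} \in A_1$. By Proposition \ref{colimit}(3), some elliptic element of $B'$ maps to an elementary matrix of $\E_{3m}(\Lambda)$ with entry $\omega_i$. It is killed by $\rho_i$, so it lies in $\mathcal{N}$. By the Steinberg relations, the normal subgroup $\rho(\mathcal{N})$ then contains every generator of $\St_{3m}(\Lambda)$ whose entry lies in the ideal $(\omega_1,\ldots,\omega_c)$. Killing these generators gives $\St_{3m}(R)$, which proves the claim.

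By Proposition \ref{select} there is a $K$-variety $W$ with $\bar\pi(W) \cong \St_{3m}(R)$. Proposition \ref{realize} gives the required degeneration.
\end{proof}

\begin{example}
Let $R=k[z]$. Then $\St_{3m}(R)=\SL_{3m}(k[z])$ by Theorem \ref{known}(1). This is a nonuniform lattice in the group $\SL_{3m}$ over a local field of positive characteristic. For large $m$, Theorem \ref{main} shows that it is the fundamental group of the Berkovich space of a smooth projective surface over $\mathbb{C}((t))$.
\end{example}

\section{Application to Degenerations of Surfaces of General Type}\label{application}

We now take $d=2$ and make two choices of the algebra $R$.

\begin{proof}[Proof of Theorem \ref{universal}(1)]
There is a finitely presented acyclic group $\Gamma$ which contains every finitely presented group \cite{BDM}. Let $L$ be the Leavitt algebra of type $(1,2)$ over $k$. This is a nonzero finitely presented algebra with $L \cong L^2$ as right modules \cite{Leavitt}, so it has no homomorphism to a nonzero finite ring. Apply Theorem \ref{main} to $R=k[\Gamma] \otimes_k L$, and put $N=3m$.

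Ershov and Jaikin-Zapirain \cite{EJ} prove that $\St_N(R)$ has property (T) for every finitely generated ring $R$ and every $N \geq 3$. Given a finite quotient of $\St_N(R)$, the elements $a \in R$ for which all $x_{ij}(a)$ become trivial form a two-sided ideal of finite index. This ideal must be $R$, so the quotient is trivial.

It remains to embed $\Gamma$. Consider the elements in the image of $\St_{N-1}(R) \to \St_N(R)$ whose matrix is $\mathrm{diag}(g,1,\ldots,1)$ with $g \in \Gamma$. They form a group $\widetilde{\Gamma}$. Since $\Gamma$ is perfect, $\widetilde{\Gamma} \to \Gamma$ is surjective by Whitehead's lemma. Its kernel is central, because an element of $\St_{N-1}(R)$ with trivial matrix becomes central in $\St_N(R)$ \cite[proof of Theorem 5.1]{Milnor}. A central extension of an acyclic group splits, so $\Gamma$ embeds in $\St_N(R)$.
\end{proof}

The dual complex just constructed has no nontrivial connected finite cover. As finitely generated linear groups are residually finite, it also carries no nontrivial local system of finite rank over any field. Nevertheless its fundamental group has unsolvable word problem.

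\begin{proof}[Proof of Theorem \ref{universal}(2)]
Fix a finitely presented group $\Gamma$ with unsolvable word problem. For a word $w$ in its generators, let $R_w$ be obtained from $k[\Gamma]$ by adjoining noncommuting variables $a,b$ and the relation $a(w-1)b=1$. If $w=1$ in $\Gamma$, then $R_w=0$. Otherwise $w-1$ acts with infinite rank on the space $k[\Gamma]$, which has countable dimension. The relation can then be solved by linear maps $a,b$, so $R_w \neq 0$. Therefore $\St_{3m}(R_w)$ is trivial if and only if $w=1$.

For each $m \geq 2$ one can write down a finite presentation of $\St_{3m}(R_w)$, as in \cite{KrsticMcCool}. Start from a finite presentation of $R_w$ as a ring, and take as generators the entries of one family for $1$ and one for each ring generator. The relations say that these families are balanced and compatible, and that the ring relations hold. By Lemma \ref{families} this presents $\St_{3m}(R_w)$.

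The degenerations of Theorem \ref{main} may be taken over $\overline{\mathbb{Q}}$. Indeed, spread one out, together with the strata of its special fiber, over a finitely generated subalgebra of $\mathbb{C}$ containing $\overline{\mathbb{Q}}$. Specializing at a general closed point preserves semistability, relative ampleness, and the dual complex.

Given equations over $\overline{\mathbb{Q}}$, elimination theory allows us to check semistability, to check whether a given multiple of $K_{X/S}$ is relatively very ample, and to compute $\mathcal{D}(X_0)$. So we can enumerate the degenerations under consideration, together with presentations of the groups $\pi_1(\mathcal{D}(X_0))$. Given $w$, search through these degenerations, all $m\geq 2$, and all finite sequences of Tietze transformations, until an isomorphism $\pi_1(\mathcal{D}(X_0)) \cong \St_{3m}(R_w)$ is found. By Theorem \ref{main} the search terminates. The resulting dual complex is simply connected if and only if $w=1$. An algorithm as in the statement would therefore solve the word problem in $\Gamma$.
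\end{proof}

\end{document}
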